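\documentclass[11pt]{amsart}
\usepackage[margin=1.00in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tn}[1]{\lVert #1\rVert_{\T}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\qq}{/\!\!/}
\DeclareMathOperator{\Bohr}{Bohr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spn}{span}
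\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Uniform norm discretization for arbitrary spectra]{Sampling discretization of the uniform norm for\\
trigonometric polynomials with arbitrary spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be any finite subset of $\Z^d$, and let $q(Q)$ be the size of its largest
dissociated subset. We prove that the smallest norming set of constant $2$ for
the trigonometric polynomials with frequencies in $Q$ has between $e^{cq(Q)}$
and $e^{Cq(Q)}$ points, where $c,C>0$ are absolute constants. Lacunary subsets
of the spectrum are therefore the only obstruction to discretizing the uniform
norm, and polynomially many points suffice if and only if $q(Q)=O(\log|Q|)$.
The logarithm of the optimal number of points is determined in the same way for
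every norming constant $1+\eps\le2$. We also show that, as $\eps\to0$,
Bernstein's construction of norming sets from nets uses at most the $(2+o(1))$th
power of the optimal number of points, uniformly in $Q\ni0$, and that the exponent
$2$ is sharp. The results hold on every compact abelian group. They imply that
the Bohr set of the large spectrum of a set has polynomial density. The proofs
lift the spectrum to short vectors of a Euclidean lattice and use the Voronoi
tiling of that lattice. The lift is controlled by a reverse Minkowski
inequality, which rests on the solution of the slicing problem.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\T=\R/\Z$, and write $\tn t$ for the distance from $t$ to the nearest
integer. Let $G$ be a compact abelian group with Haar probability measure $\mu$.
We write the dual group $\widehat G$ additively, denote the pairing by
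$\pair\gamma x\in\T$, and put $e_\gamma(x):=e^{2\pi\ii\pair\gamma x}$. The main
example is $G=\T^d$, $\widehat G=\Z^d$, and nothing is lost by keeping only this
case in mind. For a nonempty finite set $Q\subset\widehat G$, let
\[
 \cT(Q):=\Bigl\{\sum_{\gamma\in Q}c_\gamma e_\gamma:\ c_\gamma\in\C\Bigr\}.
\]
A finite set $W\subset G$ is a \emph{norming set of constant $B>1$} for
$\cT(Q)$ if
\[
 \norm f_\infty\le B\max_{w\in W}|f(w)|,\qquad f\in\cT(Q).
\]
We denote by $m(Q,B)$ the least cardinality of such a set. Throughout, $c$ and
$C$ are positive absolute constants whose values may change, and $a\asymp b$
means $ca\le b\le Ca$. In particular, these constants do not depend on $d$.

The behaviour of $m(Q,B)$ depends strongly on $Q$. If $Q$ is an interval of
integers, then $m(Q,2)\asymp|Q|$ by a classical theorem of Bernstein. If $Q$ is
lacunary, then $m(Q,B)$ is exponential in $|Q|$ for each fixed $B$; see Kashin,
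Konyagin and Temlyakov \cite{KKT}. For the hyperbolic cross
\[
 \Gamma(N,d):=\Bigl\{k\in\Z^d:\ \prod_{i=1}^d\max\{|k_i|,1\}\le N\Bigr\},
\]
Dai and Prymak \cite{DP} recently improved a bound from \cite{DPTT} by showing
that $(C/\eps)^{d-1}N^{1+\eps}$ points suffice when $B=(C/\eps)^{d-1}$. They
also found an obstruction in high dimension:
\begin{equation}\label{eq:DP}
 m\bigl(\{-1,0,1\}^d,B\bigr)\ge\Bigl(\frac{\pi d}{2e\log B}\Bigr)^{d/2}.
\end{equation}
Thus even this cube admits no norming set whose size is polynomial in $|Q|$.
Sufficient conditions for polynomial discretization are studied in \cite{KT},
and \cite[Section~7]{DKT} surveys the subject. These results lead to a general
question: which feature of the spectrum $Q$ determines the number of points?

We answer this question up to an absolute constant in the exponent. A set
$D\subset\widehat G$ is \emph{dissociated}, or quasi-independent, if
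$\sum_{\lambda\in D}a_\lambda\lambda=0$ with $a_\lambda\in\{-1,0,1\}$ forces
all $a_\lambda$ to vanish. The \emph{additive dimension} of $Q$ is
\[
 q(Q):=\max\{|D|:\ D\subset Q\text{ is dissociated}\}.
\]
We write $kQ:=Q+\dots+Q$ for the $k$-fold sumset.

\begin{theorem}\label{thm:main}
Let $Q\subset\widehat G$ be a finite set with $|Q|\ge2$.
\begin{enumerate}[\rm (i)]
\item For every $B\ge2$,
\begin{equation}\label{eq:main}
 \frac{q(Q)}{12B^2}\le\log m(Q,B)\le Cq(Q).
\end{equation}
In particular, $\log m(Q,2)\asymp q(Q)$.
\item If $0\in Q$, $\eps\in(0,1]$ and $k:=\lceil\eps^{-1/2}\rceil$, then
\[
 \log m(Q,1+\eps)\asymp q(kQ).
\]
\end{enumerate}
\end{theorem}

We make three comments. First, the condition $0\in Q$ is only a normalisation,
because $m(Q,B)$ is unchanged when $Q$ is translated.

Second, the theorem identifies the spectra that admit polynomial discretization.
A family of sets $Q$ satisfies $m(Q,B)\le|Q|^{O(1)}$ for some fixed $B>1$, or
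equivalently for every fixed $B>1$, if and only if $q(Q)=O(\log|Q|)$. The
obstruction \eqref{eq:DP} is then seen to be of the same kind as the lacunary
one, since the cube contains dissociated sets of size of order $d\log d$; see
\cite{LY}.

Third, both sides of \eqref{eq:main} give the correct order for suitable $Q$
(Remark~\ref{rem:B}). The theorem does not contain the exponent $1+\eps$ of
\cite{DP}, which concerns large $B$ and is not determined by $q(Q)$. Our norming
sets are also not explicit, although random points suffice.

The lower bound in \eqref{eq:main} is a standard application of Riesz products.
The content of the theorem is the upper bound. The earlier general results known
to us are of two kinds. Pisier \cite{Pisier} and Bourgain \cite{Bourgain}
treated the proportional case that characterises Sidon sets. By their work, if
$\log m(Q,2)\ge\delta|Q|$, then $q(Q)\ge c(\delta)|Q|$. (Bourgain calls a
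quantity of this type the arithmetical diameter of $Q$.) For arbitrary $Q$, a
maximal dissociated subset generates $Q$ with coefficients in $\{-1,0,1\}$, and
this yields $\log m(Q,2)\le Cq(Q)\log(2q(Q))$. That estimate never gives
polynomial discretization for a family with $|Q|\to\infty$.

To describe our norming sets, equip $G$ with the pseudometric
\[
 \varrho_Q(x,y):=\max_{\gamma\in Q}\tn{\pair\gamma{x-y}}.
\]
Its balls are the translates of the Bohr sets
$\Bohr(Q,\delta):=\{x:\varrho_Q(x,0)\le\delta\}$. A set is a $\delta$-net if the
closed balls of radius $\delta$ around its points cover $G$. Let $\cN(Q,\delta)$
be the least cardinality of a $\delta$-net. Bernstein's argument shows that nets
are norming sets (Lemma~\ref{lem:net}):
\begin{equation}\label{eq:bernstein}
 m(Q,1+\eps)\le\cN\bigl(Q,\sqrt\eps/12\bigr),\qquad0<\eps\le1.
\end{equation}
The upper bounds in Theorem~\ref{thm:main} come from our second result, which
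replaces the classical estimate $\cN(Q,\delta)\le\lceil q(Q)/\delta\rceil^{q(Q)}$.

\begin{theorem}\label{thm:net}
For every finite $Q\subset\widehat G$ and every $\delta\in(0,1/2]$,
\[
 \frac1{\mu(\Bohr(Q,\delta))}\le\cN(Q,\delta)\le\delta^{-Cq(Q)}.
\]
\end{theorem}

For norming constants close to $1$ we can compare nets with optimal norming sets
directly, and obtain the best possible exponent.

\begin{theorem}\label{thm:square}
For every $\tau>0$ there is a constant $K_\tau\ge1$, depending only on $\tau$,
such that for every finite $Q\subset\widehat G$ with $0\in Q$ and every
$\eps>0$,
\begin{equation}\label{eq:square}
 \cN(Q,K_\tau\eps)\le m(Q,1+\eps)^{2+\tau}.
\end{equation}
Consequently, for $0<\eps\le(12K_\tau)^{-2}$,
\begin{equation}\label{eq:two-sided}
 \cN\bigl(Q,\sqrt\eps/12\bigr)^{1/(2+\tau)}\le m(Q,1+\eps)\le
 \cN\bigl(Q,\sqrt\eps/12\bigr).
\end{equation}
For no $\eps\in(0,1]$ can the exponents in \eqref{eq:two-sided} be replaced by
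a number larger than $1/2$ on the left, or by a number smaller than $1$ on the
right.
\end{theorem}

It follows from these theorems that random points, arbitrary linear
measurements, and the Remez and Nikolskii inequalities for $\cT(Q)$ are all
governed by $q(Q)$; see Corollary~\ref{cor:equiv}. There are also consequences
in additive combinatorics. For instance, if a set has measure $\alpha$, then the
Bohr set of its large spectrum has measure at least $\alpha^{O(1)}$. The usual
deduction from Chang's lemma \cite{Chang} gives only
$\alpha^{O(\log\log(1/\alpha))}$; see Corollary~\ref{cor:additive}.

Let us outline the proofs. Suppose first that $Q$ consists of vectors of length
at most $1$ in a Euclidean lattice $L$. Each point $y$ of the Voronoi cell of $L$
satisfies $|b\cdot y|\le|b|^2/2$ for all $b\in L$. Hence the Voronoi cell lies in
the polar of $Q$, however many points $Q$ has, and its volume is known exactly.
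This gives efficient nets. The determinant of $L$ enters twice, through the
volume of the cell and through the volume of the dual torus, which explains the
exponent $2$.

The main task is to reduce an arbitrary spectrum to this situation. We choose
frequencies $\lambda_1,\dots,\lambda_j\in Q$ that maximise a potential defined
by the densest sublattice of their lattice of integer relations. Maximality
forces each $\gamma\in Q$ to be an integer combination of the $\lambda_i$ whose
coefficient vector is short modulo a sublattice of relations. This sublattice
depends on $\gamma$, but the submodularity of the logarithm of the determinant
allows us to merge all of them at small cost. Finally, the potential is bounded
by a reverse Minkowski inequality. The only deep input is the bound of Regev and
Stephens-Davidowitz \cite{RS} for the covering radius of stable lattices,
combined with the slicing theorem of Klartag and Lehec \cite{KL}.

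Section~2 contains the elementary facts on nets and dissociated sets, and
Section~3 those on lattices. The Euclidean model is constructed in Section~4.
The main theorems are proved in Section~5, and their consequences are derived in
Section~6. In Section~7 we treat solid spectra, including hyperbolic crosses,
and prove the sharpness assertion of Theorem~\ref{thm:square}.

\section{Nets, norming sets and dissociated sets}

The results of this section are classical in substance. We include the short
proofs. Comparing measures, and using a maximal $\delta$-separated set, we have
\begin{equation}\label{eq:packing}
 \frac1{\mu(\Bohr(Q,\delta))}\le\cN(Q,\delta)\le\frac1{\mu(\Bohr(Q,\delta/2))}.
\end{equation}

\begin{lemma}\label{lem:net}
Let $f\in\cT(Q)$, and suppose that $|f(x)|=\norm f_\infty$. If
$\varrho_Q(x,y)\le\delta\le1/12$, then
\[
 |f(y)|\ge(1-54\delta^2)\norm f_\infty.
\]
In particular, for $0<\eps\le1$, every $(\sqrt\eps/12)$-net is a norming set of
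constant $1+\eps$.
\end{lemma}

\begin{proof}
Let $f=\sum c_\gamma e_\gamma$ and $\norm f_\infty=1$. Choose
$\theta_\gamma\in[-\delta,\delta]$ with
$\theta_\gamma\equiv\pair\gamma{y-x}\pmod1$, and put
\[
 g(t):=\sum_{\gamma\in Q}c_\gamma e_\gamma(x)e^{2\pi\ii\theta_\gamma t},
 \qquad S:=\sup_{t\in\R}|g(t)|.
\]
For integer $t$ we have $g(t)=f(x+t(y-x))$, so $|g|\le1$ on $\Z$. Bernstein's
inequality for functions of exponential type \cite[Chapter~11]{Boas} gives
$|g'|\le2\pi\delta S$ and $|g''|\le4\pi^2\delta^2S$ on $\R$. The first estimate
yields $S\le1+\pi\delta S$, and hence $S\le(1-\pi/12)^{-1}$. The second then
yields $|g(1)+g(-1)-2g(0)|\le54\delta^2$. Since $|g(0)|=1$ and $|g(-1)|\le1$, we
get $|g(1)|\ge1-54\delta^2$. For $\delta=\sqrt\eps/12$ this is at least
$1-\eps/2\ge(1+\eps)^{-1}$.
\end{proof}

\begin{lemma}\label{lem:riesz}
Let $D$ be a finite dissociated set, and let $g=\sum_{\lambda\in D}c_\lambda e_\lambda$
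with $|c_\lambda|\le1$. Then, for $t,a>0$,
\[
 \int_Ge^{t\re g}\,d\mu\le e^{t^2|D|/2},
 \qquad
 \mu\{|g|\ge a|D|\}\le4e^{-a^2|D|/4}.
\]
\end{lemma}

\begin{proof}
For $|u|\le1$ we have $e^{tu}\le\cosh t+u\sinh t$. As $D$ is dissociated, the
product $\prod_{\lambda\in D}(\cosh t+\re(c_\lambda e_\lambda)\sinh t)$ has
integral $(\cosh t)^{|D|}\le e^{t^2|D|/2}$. This proves the first estimate. If
$|g|\ge a|D|$, then $\re(\omega g)\ge a|D|/\sqrt2$ for some
$\omega\in\{\pm1,\pm\ii\}$. The second estimate follows from Markov's inequality
with $t=a/\sqrt2$.
\end{proof}

The lower bound in \eqref{eq:main} holds for arbitrary linear measurements.

\begin{lemma}\label{lem:lower}
Let $|Q|\ge2$ and $B>1$. Suppose that $\ell_1,\dots,\ell_m$ are linear
functionals of norm at most $1$ on $(\cT(Q),\norm\cdot_\infty)$ and that
$\norm f_\infty\le B\max_i|\ell_i(f)|$ for all $f\in\cT(Q)$. Then
$\log m\ge q(Q)/(12B^2)$.
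\end{lemma}

\begin{proof}
Let $D\subset Q$ be dissociated with $|D|=q:=q(Q)$, and let
$f:=\sum_{\lambda\in D}e_\lambda$. Put
\[
 g_i(x):=\ell_i\bigl(f(\cdot+x)\bigr)=\sum_{\lambda\in D}\ell_i(e_\lambda)e_\lambda(x).
\]
Every translate of $f$ has norm $q$, so the sets $\{|g_i|\ge q/B\}$ cover $G$.
By Lemma~\ref{lem:riesz}, $4m\ge e^{q/(4B^2)}$. Since $m\ge|Q|\ge2$, we have
$m^3\ge4m$, and the claim follows.
\end{proof}

Combining Lemmas~\ref{lem:net} and \ref{lem:lower} with $B=2$, we obtain
\begin{equation}\label{eq:q-net}
 q(Q)\le48\log m(Q,2)\le48\log\cN(Q,1/12),\qquad|Q|\ge2.
\end{equation}

The last lemma of this section counts subset sums. The use of minimal
representations for this purpose is known; compare \cite{Bedert}.

\begin{lemma}\label{lem:count}
Let $\lambda_1,\dots,\lambda_j\in Q$, with repetitions allowed, and let
$0<u\le1$. The sums $\sum_{i\in I}\lambda_i$, $I\subset\{1,\dots,j\}$, take at
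most $u^{-2q(Q)}e^{2uj}$ distinct values.
\end{lemma}

\begin{proof}
Order the vectors with $j$ nonnegative integer coordinates first by the sum of
the coordinates and then lexicographically. For a subset sum $\sigma$, let $a$ be
the first such vector with $\sum a_i\lambda_i=\sigma$. Then $\sum a_i\le j$.
Suppose that a nonzero $b\in\{-1,0,1\}^j$, supported in the support of $a$,
satisfies $\sum b_i\lambda_i=0$. Then $a+b$ and $a-b$ are both nonnegative and
represent $\sigma$, and one of them precedes $a$, which is impossible. Hence the
$\lambda_i$ with $a_i\ne0$ are distinct and form a dissociated set, so the
support of $a$ has at most $q:=q(Q)$ elements. A given set of size $l$ is the
support of $\binom jl$ vectors $a$ with $\sum a_i\le j$. The number of subset
sums is therefore at most
\[
 \sum_{l\le q}\binom jl^2\le u^{-2q}\Bigl(\sum_{l=0}^j\binom jlu^l\Bigr)^2
 \le u^{-2q}e^{2uj}.\qedhere
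\]
\end{proof}

\section{Gaussian sums over lattices}

By a lattice we mean a discrete subgroup $L$ of a Euclidean space, not
necessarily of full rank. Any subgroup of $L$ is called a sublattice. We denote
by $\rk L$ the rank of $L$ and by $\det L$ its covolume in $\spn L$, with
$\det\{0\}:=1$. The dual lattice $L^*$ is taken in $\spn L$, so that
$\det L^*=1/\det L$. The Voronoi cell is
\[
 V(L):=\{y\in\spn L:\ |y|\le|y-b|\text{ for all }b\in L\}.
\]
It is a symmetric convex body of volume $\det L$ whose translates by $L$ tile
$\spn L$. Expanding the squares in its definition gives
\begin{equation}\label{eq:voronoi}
 |b\cdot y|\le|b|^2/2,\qquad b\in L,\quad y\in V(L).
\end{equation}

For a sublattice $M\subset L$, put $\overline M:=L\cap\spn M$, and call $M$
primitive if $M=\overline M$. The orthogonal projection of $L$ onto $M^\perp$ is
a lattice, which we denote by $L\qq M$. We have
\begin{equation}\label{eq:det}
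 \det M=[\overline M:M]\det\overline M,
 \qquad
 \det L=\det\overline M\cdot\det(L\qq M).
\end{equation}
A lattice has only finitely many sublattices of determinant below a given bound,
and every sublattice of $\Z^j$ has determinant at least $1$. We shall need the
following standard inequality; see \cite{Grayson}.

\begin{lemma}\label{lem:submod}
If $M$ and $N$ are sublattices of the same lattice, then
\[
 \det(M+N)\det(M\cap N)\le\det M\det N.
\]
\end{lemma}

\begin{proof}
The groups $M/(M\cap N)$ and $(M+N)/N$ are isomorphic. If $t$ is the order of
their torsion subgroups, then \eqref{eq:det} gives
\[
 \frac{\det M}{\det(M\cap N)}=\frac{\det\bigl(M\qq(M\cap N)\bigr)}t,
 \qquad
 \frac{\det(M+N)}{\det N}=\frac{\det\bigl((M+N)\qq N\bigr)}t.
\]
The lattice $(M+N)\qq N$ is an orthogonal projection of $M\qq(M\cap N)$ and has
the same rank. Its determinant is therefore no larger.
\end{proof}

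A lattice is \emph{stable} if its determinant is $1$ and all its sublattices have
determinant at least $1$.

\begin{theorem}[\cite{RS,KL}]\label{thm:RS}
There is an absolute constant $A_0$ such that, for every stable lattice $L$ of
rank $k$, all points $y\in V(L)$ satisfy $|y|\le A_0\sqrt k$.
\end{theorem}

Regev and Stephens-Davidowitz \cite[Section~6]{RS} proved this conditionally on
the slicing conjecture. That conjecture is now a theorem of Klartag and Lehec
\cite{KL}, whose proof uses a bound of Guan. It states that there is an absolute
constant $A_1$ such that $\int_V|x|^2\,dx\le A_1^2k$ for every centred convex
body $V\subset\R^k$ of volume $1$ whose covariance matrix is scalar.

For the reader's convenience we recall the deduction in \cite{RS}. For a lattice
of determinant $1$, let $J(L):=\int_{V(L)}|x|^2\,dx$, which is the mean value of
$\dist(\cdot,L)^2$. One shows by induction on $k$ that $J\le A_1^2k$ on the
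compact set of stable lattices of rank $k$ in $\R^k$. Let $L$ maximise $J$ on
this set. If $L$ has a sublattice $M$ with $\det M=1$ and $0<\rk M<k$, then $M$
and $L\qq M$ are stable. Since $V(M)\times V(L\qq M)$ is a fundamental domain of
$L$, we get $J(L)\le J(M)+J(L\qq M)$. If there is no such sublattice, then $L$ is
a local maximum of $J$ among all lattices of determinant $1$. The derivative of
$J(e^{tS}L)$ at $t=0$ equals $2\int_{V(L)}Sx\cdot x\,dx$ and vanishes for every
traceless matrix $S$. Hence $V(L)$ has scalar covariance, and the slicing theorem
applies. Finally, averaging $\dist(y,L)\le\dist(x,L)+\dist(y-x,L)$ over $x$
proves Theorem~\ref{thm:RS} with $A_0=2A_1$.

For $T>0$, define
\[
 \Theta_T(L):=\sum_{b\in L}e^{-\pi|b|^2/T^2},
 \qquad
 \Delta(L):=\min_{M\subset L}\det M,
\]
where the minimum includes the zero sublattice. Put $A:=e^{\pi A_0^2}$. The
following reverse Minkowski inequality is derived by the splitting method of
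\cite{RS}.

\begin{lemma}\label{lem:gauss}
For every lattice $L$ and every $T>0$,
\[
 \Theta_T(L)\le\frac{(T+A)^{\rk L}}{\Delta(L)}.
\]
\end{lemma}

\begin{proof}
Suppose first that $L$ is stable of rank $k$. For $b\in L$ and $y\in V(L)$,
convexity and Theorem~\ref{thm:RS} give
\[
 \frac{|b+y|^2}{(T+1)^2}
 \le\frac T{T+1}\cdot\frac{|b|^2}{T^2}+\frac{|y|^2}{T+1}
 \le\frac{|b|^2}{T^2}+\frac{A_0^2k}{T+1}.
\]
Integrating over the Voronoi tiling, we find
\[
 (T+1)^k=\int_{\spn L}e^{-\pi|z|^2/(T+1)^2}\,dz\ge A^{-k/(T+1)}\Theta_T(L).
\]
Since $A^t\le1+t(A-1)$ for $0\le t\le1$, this yields $\Theta_T(L)\le(T+A)^k$.

For general $L$ we use induction on the rank, the case of rank $0$ being trivial.
Choose a nonzero sublattice $M$, of rank $k$ say, that minimises
$\sigma:=(\det M)^{1/\rk M}$. Then $M$ is primitive and $\sigma^{-1}M$ is stable.
Thus
\[
 \Theta_T(M)\le(T/\sigma+A)^k\le\frac{(T+A)^k}{\min\{1,\sigma^k\}}.
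\]
Put $L':=L\qq M$. By the Poisson summation formula, the Gaussian sum over a
translate of $M$ in $\spn M$ is at most $\Theta_T(M)$. Hence
$\Theta_T(L)\le\Theta_T(M)\Theta_T(L')$, and it remains to check that
\[
 \Delta(L)\le\min\{1,\sigma^k\}\,\Delta(L').
\]
Each sublattice $N'\subset L'$ has a preimage $N\subset L$ with
$\det N=\sigma^k\det N'$ and $\rk N=k+\rk N'$. This proves the inequality when
$\sigma\le1$. If $\sigma>1$, the minimality of $\sigma$ gives
$\det N'\ge\sigma^{\rk N'}\ge1$, so that $\Delta(L')=1\ge\Delta(L)$.
\end{proof}

\section{A Euclidean model for the spectrum}

Fix a finite set $Q\subset\widehat G$. A \emph{tuple} is a finite sequence
$\Lambda=(\lambda_1,\dots,\lambda_j)\in Q^j$, $j\ge0$, with repetitions allowed.
We write $|\Lambda|:=j$. Its lattice of relations is
\[
 \cR(\Lambda):=\Bigl\{a\in\Z^j:\ \sum_{i=1}^ja_i\lambda_i=0\Bigr\}.
\]
A \emph{model} of $Q$ is a tuple $\Lambda\in Q^j$ together with a sublattice
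$M\subset\cR(\Lambda)$ that has the following property: for every $\gamma\in Q$
there is $v_\gamma\in\Z^j$ such that
\begin{equation}\label{eq:model}
 \gamma=\sum_{i=1}^j(v_\gamma)_i\lambda_i
 \qquad\text{and}\qquad
 \dist(v_\gamma,\spn M)\le1.
\end{equation}
The \emph{rank} of the model is $n:=j-\rk M$.

\subsection{From models to nets}

\begin{proposition}\label{prop:tiling}
If $(\Lambda,M)$ is a model of $Q$ of rank $n$, then, for every integer $k\ge1$,
\[
 \cN(Q,1/k)\le k^n(\det M)^2.
\]
\end{proposition}

\begin{proof}
Let $E:=M^\perp\subset\R^j$, so that $\dim E=n$, and let $P$ be the orthogonal
projection onto $E$. Put
\[
 \overline M:=\Z^j\cap\spn M,\qquad L:=P\Z^j,\qquad V:=V(L).
\]
For $y\in E$ and $a\in\Z^j$ we have $y\cdot Pa=y\cdot a$. Therefore
$L^*=\Z^j\cap E$, and in particular $L^*\subset L$. By \eqref{eq:det},
$\det L=1/\det\overline M$, whence
\[
 [k^{-1}L:L^*]=k^n(\det\overline M)^2.
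\]
In the same way, the orthogonal projection of $\Z^j$ onto $\spn M$ is
$\overline M^{\,*}$. Consider the group
\[
 H:=\{y\in\R^j:\ a\cdot y\in\Z\text{ for all }a\in M\}=M^*+E.
\]
Its subgroup $\Z^j+E=\overline M^{\,*}+E$ has index $[\overline M:M]$. Since
$E=k^{-1}L+k^{-1}V$ and $L^*\subset\Z^j$, it follows that
\[
 H=U+\Z^j+k^{-1}V
\]
for a finite set $U$ with
\[
 |U|\le[\overline M:M]\,k^n(\det\overline M)^2\le k^n(\det M)^2.
\]

For $x\in G$, choose $y(x)\in\R^j$ with $y(x)_i\equiv\pair{\lambda_i}x\pmod1$.
Then $y(x)\in H$, because $M\subset\cR(\Lambda)$. Moreover,
$\pair\gamma x\equiv v_\gamma\cdot y(x)\pmod1$ for $\gamma\in Q$. Thus $G$ is
covered by the sets
\[
 G_u:=\{x\in G:\ y(x)\in u+\Z^j+k^{-1}V\},\qquad u\in U.
\]
If $x,x'\in G_u$, then there are $z,z'\in V$ such that, for all $\gamma\in Q$,
\[
 \pair\gamma{x-x'}\equiv k^{-1}v_\gamma\cdot(z-z')
 =k^{-1}Pv_\gamma\cdot(z-z')\pmod1.
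\]
Now $Pv_\gamma\in L$, and $|Pv_\gamma|\le1$ by \eqref{eq:model}. Hence
\eqref{eq:voronoi} gives $\varrho_Q(x,x')\le1/k$. Choosing one point from each
nonempty $G_u$, we obtain the required net.
\end{proof}

\subsection{The potential of a tuple}

Let $s\ge2$ be a real parameter. For $\Lambda\in Q^j$ and a sublattice
$M\subset\cR(\Lambda)$, define
\[
 \varphi_\Lambda(M):=\log\det M+(j-\rk M)\log s,
 \qquad
 \Phi_s(\Lambda):=\min_{M\subset\cR(\Lambda)}\varphi_\Lambda(M).
\]
The potential $\Phi_s$ is nonnegative and vanishes on the empty tuple. We
estimate it by means of the integral
\[
 Z_T(\Lambda):=\int_G\exp\Bigl(-\pi T^2\sum_{i=1}^j\tn{\pair{\lambda_i}x}^2\Bigr)\,d\mu(x).
\]

\begin{lemma}\label{lem:potential}
For every $\Lambda\in Q^j$, $s\ge2$ and $T>0$,
\[
 \Phi_s(\Lambda)\le\log\frac1{Z_T(\Lambda)}+\frac{As}T\,j.
\]
\end{lemma}

\begin{proof}
By the Poisson summation formula,
\[
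 e^{-\pi T^2\tn t^2}\le\sum_{l\in\Z}e^{-\pi T^2(t+l)^2}
 =\frac1T\sum_{a\in\Z}e^{-\pi a^2/T^2}e^{2\pi\ii at}.
\]
Multiply these inequalities for $t=\pair{\lambda_i}x$, $1\le i\le j$, and
integrate over $G$. This gives $Z_T(\Lambda)\le T^{-j}\Theta_T(\cR(\Lambda))$.
We now apply Lemma~\ref{lem:gauss} to the lattice $s^{-1}\cR(\Lambda)$, with $T/s$
in place of $T$. Since $A\ge1$ and $\rk\cR(\Lambda)\le j$, we obtain
\[
 Z_T(\Lambda)\le T^{-j}\Bigl(\frac Ts+A\Bigr)^j
 \max_{M\subset\cR(\Lambda)}\frac{s^{\rk M}}{\det M}
 =\Bigl(1+\frac{As}T\Bigr)^je^{-\Phi_s(\Lambda)}.\qedhere
\]
\end{proof}

\subsection{Construction of a model}

The next proposition is the central step of the paper. It produces a single
model for the whole spectrum from estimates on individual tuples.

\begin{proposition}\label{prop:model}
Let $r\ge1$ be an integer, and put $\kappa_r:=2^{-r-3}$. Let $s\ge2$ and $h\ge0$,
and assume that
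\begin{equation}\label{eq:hyp}
 \Phi_s(\Lambda)\le h+\kappa_r|\Lambda|\qquad\text{for every tuple }\Lambda.
\end{equation}
Then $Q$ has a model $(\Lambda,M)$ whose rank $n$ satisfies
\[
 s^n\det M\le e^{(1+4/r)h}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the choice of $\Lambda$.} For $\eta>\kappa_r$, define
\[
 F(\eta):=\max_\Lambda\bigl(\Phi_s(\Lambda)-\eta|\Lambda|\bigr).
\]
By \eqref{eq:hyp} and comparison with the empty tuple, the maximum is attained
and $0\le F(\eta)\le h$. Consider the values of $F$ at the points $2^{-i-2}$,
$0\le i\le r$, all of which exceed $\kappa_r$. By the pigeonhole principle, there
is $\eta\le1/4$ with $\eta/2>\kappa_r$ and $F(\eta/2)-F(\eta)\le h/r$. Fix this
$\eta$, let $\Lambda$ be a tuple at which $F(\eta)$ is attained, and put
$j:=|\Lambda|$. Since $F(\eta/2)\ge F(\eta)+\eta j/2$, we have
\begin{equation}\label{eq:step1}
 \eta j\le\frac{2h}r,
 \qquad
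 \Phi_s(\Lambda)=F(\eta)+\eta j\le h+\frac{2h}r.
\end{equation}
For the rest of the proof, write $\varphi:=\varphi_\Lambda$ and
$\Phi:=\Phi_s(\Lambda)$.

\emph{Step 2: lifting one frequency.} Let $\gamma\in Q$, and let
$\Lambda':=(\lambda_1,\dots,\lambda_j,\gamma)$. The maximality of $\Lambda$ gives
$\Phi_s(\Lambda')\le\Phi+\eta$. So there is a sublattice
$M'\subset\cR(\Lambda')\subset\Z^j\times\Z$ with
$\varphi_{\Lambda'}(M')\le\Phi+\eta$. Put
\[
 M_\gamma:=\{a\in\Z^j:\ (a,0)\in M'\}\subset\cR(\Lambda).
\]
If the last coordinate vanished on $M'$, we would have
\[
 \varphi_{\Lambda'}(M')=\varphi(M_\gamma)+\log s\ge\Phi+\log2>\Phi+\eta.
\]
Hence the last coordinates of the vectors in $M'$ form a group $l\Z$ with
$l\ge1$. Choose $v_\gamma\in\Z^j$ with $(-v_\gamma,l)\in M'$. Then $M'$ is the
direct sum of $M_\gamma\times\{0\}$ and $\Z(-v_\gamma,l)$, and so
\[
 \varphi(M_\gamma)+\frac12\log\bigl(l^2+\dist(v_\gamma,\spn M_\gamma)^2\bigr)
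 =\varphi_{\Lambda'}(M')\le\Phi+\eta.
\]
Since $\varphi(M_\gamma)\ge\Phi$ and $e^{2\eta}<2$, we conclude that $l=1$ and
\begin{equation}\label{eq:step2}
 \gamma=\sum_{i=1}^j(v_\gamma)_i\lambda_i,
 \qquad
 \dist(v_\gamma,\spn M_\gamma)\le1,
 \qquad
 \varphi(M_\gamma)\le\Phi+\eta.
\end{equation}

\emph{Step 3: merging the sublattices.} Let $N$ be any sublattice of
$\cR(\Lambda)$. We have $\rk(N+M_\gamma)+\rk(N\cap M_\gamma)=\rk N+\rk M_\gamma$.
Together with Lemma~\ref{lem:submod}, this gives
\[
 \varphi(N+M_\gamma)\le\varphi(N)+\varphi(M_\gamma)-\varphi(N\cap M_\gamma)
 \le\varphi(N)+\eta,
\]
where we used \eqref{eq:step2} and $\varphi(N\cap M_\gamma)\ge\Phi$. Start with a
sublattice $N$ for which $\varphi(N)=\Phi$. As long as some $M_\gamma$ is not
contained in $\spn N$, replace $N$ by $N+M_\gamma$. Each replacement increases
the rank, so there are at most $j$ of them, regardless of the size of $Q$. The
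final lattice $M$ satisfies $\spn M_\gamma\subset\spn M$ for all $\gamma\in Q$.
By \eqref{eq:step2}, $(\Lambda,M)$ is a model of $Q$, and by \eqref{eq:step1},
\[
 \log(s^n\det M)=\varphi(M)\le\Phi+\eta j\le\Bigl(1+\frac4r\Bigr)h.\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}

\subsection{Proof of Theorem~\ref{thm:net}}

The first inequality is part of \eqref{eq:packing}. Put $q:=q(Q)$, and let
$\Lambda\in Q^j$ and $0<u\le1$. For $\sigma\in\widehat G$, let $p_\sigma$ be the
proportion of the sets $I\subset\{1,\dots,j\}$ with $\sum_{i\in I}\lambda_i=\sigma$.
Parseval's identity, the Cauchy--Schwarz inequality and Lemma~\ref{lem:count}
give
\[
 \int_G\prod_{i=1}^j\cos^2\bigl(\pi\pair{\lambda_i}x\bigr)\,d\mu(x)
 =\int_G\Bigl|\prod_{i=1}^j\frac{1+e_{\lambda_i}}2\Bigr|^2d\mu
 =\sum_\sigma p_\sigma^2\ge u^{2q}e^{-2uj}.
\]
Note that $\cos^2(\pi t)\le e^{-\pi^2\tn t^2}$. For $T\ge2$, Jensen's inequality
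with the exponent $T^2/\pi\ge1$ therefore yields
\[
 Z_T(\Lambda)\ge\bigl(u^{2q}e^{-2uj}\bigr)^{T^2/\pi}
 \ge\bigl(u^{2q}e^{-2uj}\bigr)^{T^2}.
\]
By Lemma~\ref{lem:potential} with $s=2$,
\[
 \Phi_2(\Lambda)\le2T^2q\log\frac1u+\Bigl(2uT^2+\frac{2A}T\Bigr)j.
\]
Take $r:=4$, $T:=4A/\kappa_4$ and $u:=\kappa_4/(4T^2)$. These are absolute
constants, and \eqref{eq:hyp} holds with $h:=2T^2q\log(1/u)\le Cq$.
Proposition~\ref{prop:model} provides a model with $2^n\det M\le e^{2h}$. For
every integer $k\ge2$, Proposition~\ref{prop:tiling} then gives
\[
 \cN(Q,1/k)\le k^n(\det M)^2\le(2^n\det M)^{2\log_2k}\le k^{Cq}.
\]
It remains to take $k=\lceil1/\delta\rceil$, which is at most $\delta^{-2}$.
\qed

\subsection{Proof of Theorem~\ref{thm:square}}

Put
\[
 r:=\lceil8/\tau\rceil,\qquad\kappa:=\kappa_r,\qquad K_\tau:=16\pi A^2\kappa^{-3}.
\]
If $K_\tau\eps\ge1/2$, then $\cN(Q,K_\tau\eps)=1$ and \eqref{eq:square} is
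trivial. Assume that $K_\tau\eps<1/2$. Let $W$ be a norming set of constant
$1+\eps$ with $|W|=m:=m(Q,1+\eps)$.

For $\Lambda\in Q^j$ with $j\ge1$, consider the polynomial
\[
 f:=\frac1j\sum_{i=1}^j\frac{1+e_{\lambda_i}}2\in\cT(Q),
\]
for which $\norm f_\infty=f(0)=1$. Let $S:=\{|f|\ge(1+\eps)^{-1}\}$. We use the
translation argument of \cite[Section~5]{DP}. Applying the norming inequality to
all translates of $f$ shows that the sets $S-w$, $w\in W$, cover $G$. Hence
$\mu(S)\ge1/m$. By convexity and the inequality $|\sin\pi t|\ge2\tn t$,
\[
 |f(x)|^2\le\frac1j\sum_{i=1}^j\cos^2\bigl(\pi\pair{\lambda_i}x\bigr)
 \le1-\frac4j\sum_{i=1}^j\tn{\pair{\lambda_i}x}^2.
\]
Since $(1+\eps)^{-2}\ge1-2\eps$, the last sum is at most $\eps j/2$ on $S$.
Thus $Z_T(\Lambda)\ge m^{-1}e^{-\pi T^2\eps j/2}$, and Lemma~\ref{lem:potential}
gives
\begin{equation}\label{eq:phi-m}
 \Phi_s(\Lambda)\le\log m+\Bigl(\frac{\pi T^2\eps}2+\frac{As}T\Bigr)j.
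\end{equation}
This also holds for the empty tuple. Choose
\[
 k:=\Bigl\lfloor\frac4{K_\tau\eps}\Bigr\rfloor\ge8,
 \qquad s:=\sqrt k,\qquad T:=\frac{2As}\kappa.
\]
Then $As/T=\kappa/2$ and $\pi T^2\eps/2=2\pi A^2k\eps/\kappa^2\le\kappa/2$. So
\eqref{eq:phi-m} implies \eqref{eq:hyp} with $h=\log m$. By
Propositions~\ref{prop:model} and \ref{prop:tiling},
\[
 \cN(Q,1/k)\le(s^n\det M)^2\le m^{2+8/r}\le m^{2+\tau}.
\]
As $1/k\le K_\tau\eps$, this proves \eqref{eq:square}. If
$\eps\le(12K_\tau)^{-2}$, then $K_\tau\eps\le\sqrt\eps/12$, and
\eqref{eq:two-sided} follows from \eqref{eq:square} and \eqref{eq:bernstein}.
The sharpness of the exponents is shown in Section~\ref{sec:sharp}.
\qed

\subsection{Proof of Theorem~\ref{thm:main}}

The lower bound in (i) is Lemma~\ref{lem:lower} for point evaluations. For the
upper bound, Lemma~\ref{lem:net} and Theorem~\ref{thm:net} give
\[
 m(Q,B)\le m(Q,2)\le\cN(Q,1/12)\le12^{Cq(Q)}.
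\]

We turn to (ii). If $\tn{lt}\le1/12$ for $l=1,\dots,k$, then $\tn t\le1/(12k)$.
Since $0\in Q$, the set $kQ$ contains $l\gamma$ for all $\gamma\in Q$ and
$1\le l\le k$. Together with the triangle inequality, this shows that
$\Bohr(kQ,1/12)=\Bohr(Q,1/(12k))$. Applying \eqref{eq:q-net} and
Theorem~\ref{thm:net} to $kQ$, we obtain
\begin{equation}\label{eq:kQ}
 q(kQ)\asymp\log\cN\bigl(Q,1/(12k)\bigr).
\end{equation}
We have $\sqrt\eps/24\le1/(12k)\le\sqrt\eps/12$. The upper bound in (ii) thus
follows from \eqref{eq:bernstein} and \eqref{eq:kQ}.

For the lower bound, let $K_1$ be the constant of Theorem~\ref{thm:square} for
$\tau=1$. If $\eps\le(24K_1)^{-2}$, then $K_1\eps\le1/(12k)$, and
\eqref{eq:square} gives
\[
 \log\cN\bigl(Q,1/(12k)\bigr)\le3\log m(Q,1+\eps).
\]
Otherwise $k$ is bounded by an absolute constant. In that case
Theorem~\ref{thm:net} and \eqref{eq:q-net} give
\[
 \log\cN\bigl(Q,1/(12k)\bigr)\le Cq(Q)\le48C\log m(Q,2)\le48C\log m(Q,1+\eps).
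\]
In both cases \eqref{eq:kQ} completes the proof.
\qed

\section{Random sampling and other consequences}

Our first corollary shows that the norming constant can always be improved at
polynomial cost, and that random points may be used.

\begin{corollary}\label{cor:random}
Let $|Q|\ge2$, $B>1$, $\eps\in(0,1]$ and $\eta\in(0,1)$. If
\[
 m\ge(2/\eps)^{Cq(Q)}\log(2/\eta),
\]
then $m$ independent Haar-distributed points form a norming set of constant
$1+\eps$ for $\cT(Q)$ with probability at least $1-\eta$. Moreover,
\[
 m(Q,1+\eps)\le m(Q,B)^{CB^2\log(2/\eps)}.
\]
\end{corollary}

\begin{proof}
Let $\delta:=\sqrt\eps/24$, and fix a $\delta$-net with $\cN:=\cN(Q,\delta)$
points. By Theorem~\ref{thm:net}, $\cN\le(2/\eps)^{Cq(Q)}$ and every ball of
radius $\delta$ has measure at least $1/\cN$. The probability that the sample
misses one of the balls centred at the points of the net is at most
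$\cN e^{-m/\cN}$. This is at most $\eta$ when $m\ge\cN\log(\cN/\eta)$, which
holds after increasing $C$. If no ball is missed, the sample is a $2\delta$-net,
and Lemma~\ref{lem:net} applies. The second assertion follows from the first and
Lemma~\ref{lem:lower}.
\end{proof}

It is known that discretization of the uniform norm implies Remez and Nikolskii
inequalities; see \cite{TT,KT,DP}. On the logarithmic scale, all these properties
are equivalent and are measured by the additive dimension.

\begin{corollary}\label{cor:equiv}
For $|Q|\ge2$, each of the following quantities is $\asymp q(Q)$:
\begin{enumerate}[\rm (i)]
\item $\log m$, where $m$ is the least integer such that
$(\cT(Q),\norm\cdot_\infty)$ embeds linearly into $\ell_\infty^m$ with distortion
at most $2$;
\item $\log m$, where $m$ is the least number of independent Haar-distributed
points that form a norming set of constant $2$ with probability at least $1/2$;
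\item $\log(2/b)$, where
$b:=\inf_{f\in\cT(Q)}\mu\{|f|\ge\norm f_\infty/2\}$;
\item the least $p\ge1$ such that $\norm f_\infty\le4\norm f_p$ for all
$f\in\cT(Q)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Parts (i) and (ii) follow from Lemma~\ref{lem:lower} and
Corollary~\ref{cor:random}. Put $q:=q(Q)\ge1$. By Lemma~\ref{lem:net} and
Theorem~\ref{thm:net}, $b\ge\mu(\Bohr(Q,1/12))\ge e^{-Cq}$. Since
$\norm f_p\ge b^{1/p}\norm f_\infty/2$, this proves the upper bounds in (iii) and
(iv).

For the lower bounds, take $f=\sum_{\lambda\in D}e_\lambda$, where $D\subset Q$ is
dissociated and $|D|=q$. Lemma~\ref{lem:riesz} gives $b\le4e^{-q/16}$. As also
$b\le1$, we get $\log(2/b)\ge q/32$. The same lemma gives
$\norm f_p\le q/8+q(4e^{-q/256})^{1/p}$. Hence $\norm f_p\ge q/4$ forces
$q\le256\,p\log32$.
\end{proof}

We conclude with two statements of additive combinatorics. Earlier estimates
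relating additive dimension and sumsets can be found in \cite{Shkredov}.

\begin{corollary}\label{cor:additive}
The following statements hold.
\begin{enumerate}[\rm (i)]
\item For every finite $Q\subset\widehat G$ and every $k\ge1$, we have
$q(kQ)\le C\log(2k)\,q(Q)$.
\item Let $X\subset G$ have measure $\alpha>0$. For $\rho\in(0,1]$, let
$Q:=\{\gamma:\ |\widehat{\mathbf 1_X}(\gamma)|\ge\rho\alpha\}$. Then
\[
 \mu(\Bohr(Q,\delta))\ge\alpha^{C\rho^{-2}\log(1/\delta)},\qquad0<\delta\le1/2.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
In (i) we may adjoin $0$ to $Q$ and assume that $|Q|\ge2$. The claim then follows
from \eqref{eq:kQ} and Theorem~\ref{thm:net}. For (ii), note that $Q$ is finite
by Parseval's identity, and recall Chang's bound
$q(Q)\le2\rho^{-2}\log(1/\alpha)$. Indeed, if $D\subset Q$ is dissociated, we can
choose unimodular $c_\lambda$ so that $\re\sum_{\lambda\in D}c_\lambda e_\lambda$
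has mean value at least $\rho|D|$ over $X$. Jensen's inequality and
Lemma~\ref{lem:riesz} with $t=\rho$ then give
$\alpha e^{\rho^2|D|}\le e^{\rho^2|D|/2}$. Now apply Theorem~\ref{thm:net}.
\end{proof}

\section{Solid spectra and dependence on the dimension}

\subsection{A formula in terms of the convex hull}

In this section $G=\T^d$. A set $Q\subset\Z^d$ is \emph{solid} if $l\in Q$
whenever $l\in\Z^d$, $k\in Q$ and $|l_i|\le|k_i|$ for all $i$. For such sets the
answer can be read off from a volume.

\begin{corollary}\label{cor:solid}
Let $Q\subset\Z^d$ be a finite solid set containing the standard basis. Then, for
$0<\eps\le1$,
\[
 \log m(Q,1+\eps)\asymp\log\bigl(d!\,\vol(\conv Q)\bigr)+d\log(2/\eps).
\]
In particular, uniformly in $N,d\ge1$ and $\eps\in(0,1]$,
\[
 \log m\bigl(\Gamma(N,d),1+\eps\bigr)\asymp d\log(2dN/\eps).
\]
\end{corollary}

\begin{proof}
Put $K:=\conv Q$, and let $K^\circ$ be its polar body. Let $\delta\le1/12$, and
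let $x\in[-1/2,1/2)^d$ represent a point of $\Bohr(Q,\delta)$. Then
$|x_i|\le\delta$ for all $i$. Every $k\in Q$ is joined to $0$ by a lattice path
in $Q$. As $l$ moves along this path, the numbers $l\cdot x$ change by at most
$\delta$ at each step and remain within $\delta$ of an integer. Hence they remain
in $[-\delta,\delta]$. It follows that $\Bohr(Q,\delta)$ is the image of
$\delta K^\circ$, and so
\begin{equation}\label{eq:solid}
 \mu(\Bohr(Q,\delta))=\delta^d\vol(K^\circ).
\end{equation}
The Santal\'o and Bourgain--Milman inequalities \cite{BM} give
$c^d\le d!\vol(K)\vol(K^\circ)\le(2\pi)^d$. By \eqref{eq:packing},
\[
 d!\vol(K)\,(2\pi\delta)^{-d}\le\cN(Q,\delta)\le d!\vol(K)\,(C/\delta)^d.
\]
Note that $d!\vol(K)\ge2^d$, since $K$ contains the cross-polytope. The first
assertion now follows from Theorem~\ref{thm:main}(ii) and \eqref{eq:kQ}. For the
hyperbolic cross, $K$ contains $[-1,1]^d$ and $N$ times the cross-polytope, and is
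contained in $[-N,N]^d$. Therefore $\log(d!\vol(K))\asymp d\log(2dN)$.
\end{proof}

\subsection{Sharpness}\label{sec:sharp}

Fix $\eps\in(0,1]$, and put $\delta:=\sqrt\eps/12$. For $Q=\{-N,\dots,N\}\subset\Z$,
we have $m(Q,1+\eps)\ge2N+1$ and $\cN(Q,\delta)\le\lceil N/\delta\rceil$. Letting
$N\to\infty$, we see that the exponent $1$ on the right of \eqref{eq:two-sided}
cannot be lowered.

For the left-hand side, take the cube $Q_d:=\{-1,0,1\}^d$ from \eqref{eq:DP}. By
\eqref{eq:packing} and \eqref{eq:solid},
\[
 \cN(Q_d,\delta)\ge\frac{d!}{(2\delta)^d}.
\]
On the other hand, let $l:=\lceil6\sqrt{d/\eps}\,\rceil$. By Lemma~\ref{lem:net},
$l$ equally spaced points of $\T$ form a norming set of constant
$(1-14/l^2)^{-1}$ for $\cT(Q_1)$. Applying this in each variable, we find that the
product grid is a norming set for $\cT(Q_d)$ of constant
\[
 (1-14/l^2)^{-d}\le(1-14d/l^2)^{-1}\le1+\eps.
\]
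Hence $m(Q_d,1+\eps)\le l^d$, and
\[
 \limsup_{d\to\infty}\frac{\log m(Q_d,1+\eps)}{\log\cN(Q_d,\delta)}\le\frac12.
\]
This completes the proof of Theorem~\ref{thm:square}.

\begin{remark}\label{rem:B}
Both bounds in \eqref{eq:main} have the right order in $B$. For
$Q=\{-N,\dots,N\}$, we have $q(Q)\asymp\log(2N)$ and $m(Q,B)\ge2N+1$ for every
$B$. In the other direction, let $Q$ be the standard basis of $\Z^{st}$, where
$s\ge t^2$. Identify $\cT(Q)$ with the linear forms $\sum c_{ab}z_{ab}$ on the
polytorus, $1\le a\le s$, $1\le b\le t$. Sample at the points $z_{ab}=x_ay_b$ with
$x\in\{\pm1\}^s$ and $y\in\{\pm1\}^t$. By Khintchine's inequality,
\[
 \max_{x,y}\Bigl|\sum_{a,b}c_{ab}x_ay_b\Bigr|
 \ge\frac12\max_y\sum_a\Bigl|\sum_bc_{ab}y_b\Bigr|
 \ge\frac1{\sqrt{8t}}\sum_{a,b}|c_{ab}|.
\]
Thus $\log m(Q,B)\le s+t\le16\,q(Q)/B^2$ for $B=\sqrt{8t}$.
\end{remark}

\end{document}
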